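\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\e}{\varepsilon}
\newcommand{\Rs}{\mathcal R}
\newcommand{\Os}{\mathcal O}
\newcommand{\Bs}{\mathcal B}
\newcommand{\loc}{L^1_{\rm loc}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Semiclassical limit of the focusing Nonlinear Schr\"odinger equation with rational data: Continuation through all breaks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The semiclassical limit of the focusing Nonlinear Schr\"odinger equation (NLS) is usually studied by constructing a $g$-function and continuing it in the space-time plane. Tovbis and Venakides showed that the continuation passes through every regular break. It may still be stopped by a singular break, where the contour runs into the singularities of the scattering data. Apart from special families of data, it has remained unknown whether the solution has a limit for all times, even in the weak sense of Lax and Levermore.

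In this paper we prove that it does for initial data $Ae^{iS/\e}$, where $A$ and $S'$ are rational functions of $x$ or of $e^x$ on the line, or of $e^{ix}$ on the circle, subject to a nondegeneracy condition at their poles. Any number of humps is allowed, and the data are not replaced by a soliton ensemble. The mass density converges weakly at every time as $\e\to0$ outside an exponentially thin set. The limit is recovered from the unique solution of a scalar, $\e$-independent extremal problem, which takes the place of the problem for the $g$-function and involves neither a contour nor a genus. The proof rests on the subharmonicity of the determinant of a subharmonic family of non-archimedean norms.
\end{abstract}

\section{Introduction}\label{intro}

The nonlinear steepest descent method \cite{DZ}, together with the $g$-function mechanism \cite{DVZ}, is the main source of rigorous information on the focusing NLS
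\be\label{NLS}
i\e q_t+\frac{\e^2}{2}q_{xx}+|q|^2q=0,\qquad q(x,0,\e)=A(x)e^{iS(x)/\e},
\ee
in the limit $\e\to0$. The first question about this limit is whether $|q|^2$ converges, at least weakly. The corresponding question was answered for all times by Lax and Levermore \cite{LL} for the Korteweg--de Vries equation, and in \cite{JLM} for the defocusing NLS. In the focusing case the modulation equations are elliptic and the Lax operator is not self-adjoint. Analytic data have a limit for a short time \cite{Ge}. Computations indicate that the limit persists after breaking \cite{MK}, \cite{BO}, and that it is sensitive to the complex singularities of the data \cite{CM}.

Rigorous results after breaking begin with the soliton ensembles of \cite{KMM} and with the family $A=-\sech x$, $S'=-\mu\tanh x$ of \cite{TVZ}, which was treated for all times in the solitonless case. The point of first breaking is analyzed in \cite{BT}. For a single hump without phase, a variational construction of the contour was given in \cite{KR}, assuming that the density of eigenvalues continues holomorphically to the upper half-plane. Estimates of the true scattering data are obtained in \cite{FK} and reviewed in \cite{FHK}. Our starting point is the regular continuation principle of Tovbis and Venakides \cite{TV}. It says that the steepest descent asymptotics can be continued along a path in the $x,t$ plane as long as the contour avoids the singularities of the scattering data and the branchpoints stay away from $\R\cup\{\infty\}$. These conditions are not known in advance. Already for $A=\sech x$, $S=0$, the second break depends on the discreteness of the spectrum \cite{LM}.

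The goal of this paper is to prove that the weak limit exists for all times, under hypotheses that can be read off the initial data. Let $A\not\equiv0$ and $S$ be smooth real functions on $\X$, where $\X$ is the line or the circle. We call the data {\it rational} if one of the following holds:
\begin{itemize}
\item[i)] $\X=\R$, the functions $A$ and $S'$ are bounded on $\R$, both are rational in $\zeta=x$ or both are rational in $\zeta=e^x$, and $A(\pm\infty)=0$;
\item[ii)] $\X=\R/2\pi\Z$, the functions $A$ and $S'$ are rational in $\zeta=e^{ix}$, and at least one of them has a pole at $\zeta=0$;
\end{itemize}
and if, in either case,
\be\label{ND}
S'/A\ne\pm2i\quad\mbox{at every pole of $A$ or of $S'$ on the $\zeta$-sphere.}
\ee
Condition \eqref{ND} is automatic when $S=0$. Thus every nonzero real rational $A\in L^2(\R)$ is allowed, and so is every nonconstant real trigonometric polynomial, such as the modulated plane wave $1+a\cos x$. Examples with a phase are $A=S=\sech2x$ and the family of \cite{TVZ} with $\mu\ne\pm2$, solitons included.

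Let $T(x,t)$ be the transfer matrix of the Lax pair from $(0,0)$ to $(x,t)$, and let $z$ be the spectral variable. Where the steepest descent method works, the imaginary part of the $g$-function measures the exponential growth of solutions of the Lax pair. We take the growth rates themselves,
\be\label{rates}
u_v(z)=\lim_{\e\to0}\e\log|T(x,t)v|,
\ee
as the unknowns. Here $v$ runs over $K^2$, where $K$ is the field of functions of $z,\e$ generated by the scattering data of \eqref{NLS} in the complex $x$-plane. Each nonzero $f\in K$ has a growth rate $\nu(f)$, which is given by WKB analysis at $t=0$. For almost every $z$, the map $v\mapsto u_v(z)$ is the logarithm of a non-archimedean norm on $K^2$. Its (logarithmic) determinant is
\be\label{D}
D[u]=\inf\big\{u_v+u_{v'}-\nu(\det(v,v')):\ v,v'\mbox{ a basis of }K^2\big\}.
\ee
The key observation of this paper is that {\it $D[u]$ is subharmonic in $z$}, and that this follows from properties of the family $u$ that are preserved under taking maxima. We can therefore apply it to the maximum of two subsequential limits in \eqref{rates}. The maximum principle then forces the two limits to coincide. No contour has to be followed, so regular and singular breaks need not be distinguished. We obtain the following statement.

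\medskip
{\it \underline{Global continuation principle for the semiclassical limit:} Let the data in \eqref{NLS} be rational. There is a set $E\subset(0,1]$, with $|E\cap(0,\e)|\le e^{-1/\sqrt\e}$ for all $\e$, such that, as $\e\to0$ outside $E$, the measures $|q(x,t,\e)|^2dx$ converge weakly for every $t\in\R$, locally uniformly in $t$. The limit is determined by the rates \eqref{rates}, which exist at every point $(x,t)$ and form the unique solution of a scalar problem independent of $\e$.}
\medskip

By the Borel--Cantelli lemma, the convergence holds in particular along $\e=\e_0/N$, $N\to\infty$, for almost every $\e_0>0$, with one and the same limit. We know of no earlier convergence theorem for all times that covers data with several humps or periodic data with nonconstant amplitude. The conclusion is weaker than that of the steepest descent method where the latter applies: we do not obtain theta-function asymptotics for $q$, nor do we prove that the genus is finite. The set $E$ removes those $\e$ for which factors such as $\sin(\pi/\e)$ in the scattering data are abnormally small. We do not know whether it can be dispensed with.

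Several ideas are borrowed. The local description of $K$ uses the WKB triangulations of \cite{GMN}, \cite{BS} and the Borel summability of the associated cross-ratios, see \cite{Al}, \cite{Ni}; we prove the version of summability that we need. Lemma \ref{finite} is a potential-theoretic counterpart of Cartan's Wronskian argument, compare \cite{Er}. In dimension two it is essentially due to Eremenko and Sodin \cite{ES}. Our proof of it uses the sup-convolution from the theory of viscosity solutions \cite{CIL}. The passage to the field $K$ imitates Steinmetz's treatment of moving targets \cite{St}, and the extremal problem is modeled on the Perron process for families of norms in \cite{CS}.

The principle is proved in Section \ref{global}. Estimates of the transfer matrix are collected in Section \ref{transfer}, the field $K$ is constructed in Section \ref{field}, and the subharmonicity of \eqref{D} is Theorem \ref{subD} of Section \ref{det}.

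\section{Transfer matrix and mass density}\label{transfer}

For each $\e\in(0,1]$, problem \eqref{NLS} has a global solution that lies in all Sobolev spaces $H^s(\X)$, and the mass $M=\int_\X|q|^2dx=\int_\X A^2dx$ is conserved. We may assume that $S(0)=0$. Throughout the paper
\[
z=\xi+iY,\qquad Y>0,\qquad Y_0=2\|A\|_\infty+1 .
\]
In this section, constants $C$ depend only on $A$ and $S$ unless stated otherwise. Equation \eqref{NLS} is the compatibility condition of the Lax pair
\be\label{Lax}
\e\psi_x=(-iz\sigma_3+Q)\psi,\qquad
\e\psi_t=\Big(-iz^2\sigma_3+zQ+\frac i2\sigma_3(\e Q_x-Q^2)\Big)\psi,
\ee
where $\sigma_3={\rm diag}(1,-1)$ and $Q=\left(\begin{smallmatrix}0&q\\-\bar q&0\end{smallmatrix}\right)$. Let $T(x,t)$, $(x,t)\in\R^2$, be the matrix solution with $T(0,0)=I$. It is entire in $z$ and $\det T=1$, so that $\|T^{-1}\|=\|T\|\ge1$.

The Hermitian parts of the two matrices in \eqref{Lax} are $Y\sigma_3$ and $Y(2\xi\sigma_3+iQ)$. Hence every nonzero solution $\psi$ satisfies, with either choice of sign,
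\be\label{dlog}
\e\,d\log|\psi|=\pm Y\big[(1-2\eta_\pm)\,dx+(2\xi-2J_\pm)\,dt\big],
\ee
where
\[
\eta_+=\frac{|\psi_2|^2}{|\psi|^2},\qquad \eta_-=\frac{|\psi_1|^2}{|\psi|^2},\qquad
|J_\pm|\le2|\xi|\eta_\pm+|q|\sqrt{\eta_\pm}.
\]
In particular, $\partial_t\eta_\pm=\partial_xJ_\pm$. From now on, $\eta_\pm$ and $J_\pm$ refer to the solution $\psi^\pm$ of the next lemma.

\begin{lemma}\label{weyl}
For $Y\ge Y_0$ there are nonzero solutions $\psi^\pm$ of \eqref{Lax}, such that $\eta_\pm(\cdot,t)$ are functions on $\X$ and:

a) $\eta_\pm(x,0)\le1/5$ for all $x$;

b) $\kappa_\pm(z)=\int_\X\eta_\pm dx$ is independent of $t$, $\kappa_\pm\le C|z|^{-2}$, and $\int_\X|J_\pm|dx\le C|z|^{-1}$;

c) $\int_\R2Y\kappa_+(\xi+iY)\,d\xi=\pi M/2$ for $Y>Y_0$;

d) if $\X=\R$, then $\int_{|x|>L}\eta_+dx\to0$ as $L\to\infty$, uniformly in $\e$, $z$ and bounded $t$.
\end{lemma}

\begin{proof}
We construct $\psi^+$. For $\psi^-$ one exchanges the components and reverses $x$. At $t=0$ the ratio $r=\psi_2/\psi_1$ satisfies
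\be\label{ric}
\e r_x=2izr-\bar q-qr^2 .
\ee
As $x$ increases, the disc $|r|\le1/2$ is invariant, and in this disc solutions approach each other at least as fast as $e^{-Yx/\e}$. So there is exactly one solution on $\R$ with $|r|\le1/2$. It is holomorphic in $z$, and it is periodic if $q$ is. It defines $\psi^+$ up to a factor, and a) holds.

Both $2iz-qr$ and $2iz-2qr$ have real part at most $-Y$. Duhamel's formula for \eqref{ric} gives
\be\label{conv}
|r(x)|\le\e^{-1}\int_0^\infty e^{-Ys/\e}|A(x-s)|\,ds\le C/Y .
\ee
Applied to the $x$-derivative of \eqref{ric}, it gives $\|\e r_x\|_2\le2\|\e q_x\|_2/Y\le C/Y$. Returning to \eqref{ric}, we get
\be\label{rq}
\|2izr-\bar q\|_2\le C/Y .
\ee
Thus $\kappa_+\le\|r\|_2^2\le C|z|^{-2}$ at $t=0$. On the circle, the relation $\psi^+(x+2\pi)={\rm const}\cdot\psi^+(x)$ persists in time, so $\eta_+$ and $J_+$ are periodic and $\kappa_+$ is conserved. On the line, put $\chi=\sech(x/L)$. Then
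\be\label{flux}
\Big|\frac d{dt}\int\chi\eta_+dx\Big|\le\frac1L\int\chi|J_+|dx\le\frac1L\Big((2|\xi|+1)\int\chi\eta_+dx+M\Big),
\ee
and conservation follows from Gronwall's inequality as $L\to\infty$. In both cases $\int|J_+|dx\le2|\xi|\kappa_++\sqrt{M\kappa_+}$, which completes b). Statement d) holds at $t=0$ by \eqref{conv}. It extends to other times because $\int(1-\chi)\eta_+dx$ changes by at most $C|t|/L$, by b) and \eqref{flux}.

Finally, at $t=0$ we have $-2Y\eta_+-\Re(qr)=\frac\e2\partial_x\log(1+|r|^2)$. Hence $2Y\kappa_+=-\Re\int qr\,dx$ is a bounded nonnegative harmonic function for $Y>Y_0$. By \eqref{rq}, its value at $z=ip$ is $M/(2p)+O(p^{-2})$. Representing it by the Poisson integral over a horizontal line and letting $p\to\infty$, we obtain c).
\end{proof}

At a point where $\eta_\pm\le1/5$, the unit vectors $\psi^\pm/|\psi^\pm|$ have a determinant of modulus at least $3/5$. At such a point, every $2\times2$ matrix $H$ satisfies
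\be\label{transv}
\|H\|\le4\max_\pm|H\psi^\pm|/|\psi^\pm| .
\ee

\begin{theorem}\label{bounds}
For $(x,t)$ in a bounded set there is a constant $C$ such that
\begin{align}
\e\log\|T(x,t)\|&\le CY(1+|z|)&&\mbox{for }Y>0,\label{b1}\\
\e\log\|T(x,t)T(y,0)^{-1}\|&\le C+Y|x+2t\xi-y|&&\mbox{for }Y\ge Y_0,\ y\in\R.\label{b2}
\end{align}
\end{theorem}

\begin{proof}
We integrate along the broken line $(y,0)\to(x',0)\to(x',t)\to(x,t)$ and average over $x'\in[0,1]$. For any nonzero solution $\psi$, the derivatives of $\e\log|\psi|$ in $x$ and $t$ are bounded by $Y$ and $Y(2|\xi|+|q|)$ respectively. Since $\int_0^1|q|dx'\le\sqrt M$, the choice $y=0$ gives \eqref{b1}.

Now let $y=x+2t\xi$. Then $dx+2\xi\,dt$ integrates to zero, and \eqref{dlog} and Lemma \ref{weyl} b) give
\[
\Big|\e\log\frac{|\psi^\pm(x,t)|}{|\psi^\pm(y,0)|}\Big|\le CY\Big(\frac{1+|x|+|y|}{|z|^2}+\frac{|t|}{|z|}\Big)\le C .
\]
By \eqref{transv} at the point $(y,0)$, this proves \eqref{b2} for this $y$. The general case follows from $\e\log\|T(y,0)T(y',0)^{-1}\|\le Y|y-y'|$.
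\end{proof}

Next we express the mass of an interval through the transfer matrix. Fix $t$. For $x<x'$ and $R\ge Y_0$ put
\[
\ell=Y(x'-x)-\e\log\|T(x',t)T(x,t)^{-1}\|,\qquad
\langle F\rangle_R=\frac2\pi\int_R^{R+1}\!\!\int_\R F\,d\xi\,dY .
\]

\begin{theorem}\label{trace}
There is a function $d_R\ge0$ on $\X$, depending on $\e$ and $t$, with $\int_\X d_R\,dx\le CR^{-2}$ and with the following property. Let $x'-x\ge CR^{-2}$, and on the circle let also $x'-x\le2\pi-CR^{-2}$. Then $0\le\ell\le CY|z|^{-2}$ for $Y\ge Y_0$, and
\be\label{tr}
0\le\int_x^{x'}|q|^2-\langle\ell\rangle_R\le d_R(x)+d_R(x')+C\sqrt{\e R}.
\ee
If $\X=\R$, $\e_j\to0$ and $t_j$ is bounded, then the measures $|q(x,t_j,\e_j)|^2dx$ are tight.
\end{theorem}

\begin{proof}
The function $\ell$ is nonnegative and superharmonic in the upper half-plane, so it dominates its Poisson integral over any horizontal line. By Fatou's lemma,
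\[
\int_\R\ell(\xi+iY)\,d\xi\le\pi\liminf_{p\to\infty}p\,\ell(ip).
\]
Let $r$ solve \eqref{ric} at time $t$, with $z=ip$ and $r(x)=0$. The first component of the corresponding solution satisfies $\e\partial_x\log|\psi_1|=p+\Re(qr)$, so $\ell(ip)\le-\Re\int_x^{x'}qr$. For fixed $\e$, Duhamel's formula shows that $2pr\to-\bar q$ boundedly on $(x,x')$ as $p\to\infty$. Hence $\langle\ell\rangle_R\le\int_x^{x'}|q|^2$.

Put $\hat\ell=2Y\int_x^{x'}\eta_+$. Testing the matrix on $\psi^+$, we get $\ell\le\hat\ell\le CY|z|^{-2}$. For $Y\ge R$, our assumption gives $x'-x\ge\kappa_++\kappa_-$. By \eqref{dlog}, $\psi^+$ then grows at least as much as $\psi^-$ between $x$ and $x'$. If $(\eta_++\eta_-)(x)\le1/5$, we conclude from \eqref{transv} that $\hat\ell-\ell\le\e\log4$. So in all cases
\[
\hat\ell-\ell\le C\min(\e,Y|z|^{-2})+C(\eta_++\eta_-)(x)\,Y|z|^{-2}.
\]
Apply $\langle\cdot\rangle_R$. The first term gives at most $C\sqrt{\e R}$. The second term defines $d_R(x)$, and $\int d_R\,dx\le C\langle Y|z|^{-4}\rangle_R\le CR^{-2}$. With $\mu_R=\langle2Y\eta_+\rangle_R$ we have shown that
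\be\label{sandwich}
\int_x^{x'}\mu_R-d_R(x)-C\sqrt{\e R}\le\langle\ell\rangle_R\le\int_x^{x'}|q|^2 .
\ee

We now apply \eqref{sandwich} to the complement of $(x,x')$. On the circle this is the interval $(x',x+2\pi)$. On the line we use $(x',\infty)$ and $(x'',x)$, where $x''\to-\infty$ along a sequence on which $d_R\to0$. Since $\int_\X\mu_R=M$ by Lemma \ref{weyl} c), the result is
\[
\int_x^{x'}|q|^2\le\int_x^{x'}\mu_R+d_R(x')+C\sqrt{\e R}.
\]
Together with \eqref{sandwich}, this is \eqref{tr}.

For the last statement, fix $R$. The measures $\mu_Rdx$ are tight by Lemma \ref{weyl} b), d). For large $L$, apply \eqref{sandwich} with $x'=L$ and with a point $x\in[-2L,-L]$ at which $d_R(x)\le C/L$.
\end{proof}

\section{Field of scattering data}\label{field}

In this section $t=0$. The substitution $\psi=e^{iS\sigma_3/2\e}\varphi$, which is unitary for real $x$, turns the first equation in \eqref{Lax} into
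\be\label{ZS}
\e\varphi_x=\Phi\varphi,\qquad
\Phi=\begin{pmatrix}-i(z+S'/2)&A\\-A&i(z+S'/2)\end{pmatrix}.
\ee
The eigenvalues of $\Phi$ are $\pm\lambda$, where $\lambda^2=-(z+S'/2+iA)(z+S'/2-iA)$. The form $\Phi\,dx$ is rational on the $\zeta$-sphere. We consider \eqref{ZS} on the universal cover of the complement of its poles, and we fix a lift of the real $x$-axis to this cover.

The leading Laurent coefficient of $\Phi\,dx$ at each pole is invertible. At the poles of $A$ or $S'$ this is \eqref{ND}, and the coefficient does not depend on $z$. Other poles occur only in case i). They correspond to $x=\pm\infty$, and there the coefficient is $\pm i(z+c)\sigma_3$ with a real $c$.

The zeros of the quadratic differential $\lambda^2dx^2$ are called turning points. The rational functions $S'/2\pm iA$ are nonconstant and distinct. So, for all but finitely many $z$, there is at least one turning point, all turning points are simple, and $x=0$ is not one of them. We denote by $\Omega$ the upper half-plane without these finitely many values.

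Let $\tau$ be a local coordinate at a pole of $\Phi\,dx$ of order $m$. Near $\tau=0$ we have $\Phi=\lambda P\sigma_3P^{-1}$ with a holomorphic invertible $P$, and $\lambda\,dx=\gamma\tau^{-m}(1+O(\tau))d\tau$, where either sign of $\gamma$ can be chosen. We attach to the pole the following {\it ends}, each with its branch of $\lambda$. If $m=1$, the end is a punctured disc, and the sign is fixed by $-\pi/2<\arg\gamma\le\pi/2$. If $m\ge2$, the ends are the $2m-2$ sectors $\Re(\gamma\tau^{1-m})>0$ that correspond to the two signs. All lifts of these discs and sectors to the universal cover are also called ends. There are countably many, and they are labeled independently of $z$.

By the classical theory of regular and irregular singular points \cite{Wa}, each end $a$ carries a solution
\be\label{rec}
s_a=\exp\Big(\frac1\e\int\lambda\,dx\Big)\big(P|_{\tau=0}\,e_1+o(1)\big),\qquad\tau\to0,
\ee
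where $e_1,e_2$ is the standard basis. It is the Frobenius solution if $m=1$, and the subdominant solution if $m\ge2$. The line spanned by $s_a$ does not depend on the choice of $P$ or of the primitive. Locally, we make both choices holomorphic in $z$. We write $W_{ab}=\det(s_a,s_b)$.

We shall use the following fact, see \cite[Sect. 3 and 10]{BS} and \cite[Sect. 6]{GMN}. Suppose that a meromorphic quadratic differential on the sphere has at least one zero, that its zeros are simple and its poles multiple, and that no horizontal trajectory runs from a zero to a zero. Then the trajectories issuing from the zeros cut the sphere into finitely many strips and half-planes, with one zero on each boundary line, and all other trajectories run from a pole to a pole. Choosing one trajectory in each of these regions gives a triangulation, with one zero in each triangle.

Let $z_0\in\Omega$, and let $y\in\R$ not be a turning point for $z=z_0$. The integrals of $\lambda\,dx$ from a turning point to a turning point, to $0$, or to $y$ take countably many values. So we can choose an arbitrarily small $\theta>0$ for which the above fact applies to $e^{-2i\theta}\lambda^2dx^2$ at $z=z_0$, and for which $0$ and $y$ lie inside the regions.

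Parametrize a trajectory by a real variable $w$, with $\lambda\,dx=e^{i\theta}dw$. If it tends to a pole as $w\to-\infty$, then $\arg(\gamma\tau^{1-m})\to\theta$ in the case $m\ge2$, and $\Re(e^{i\theta}/\gamma)>0$ in the case $m=1$. Since $\theta>0$ is small, the trajectory enters an end, and $\lambda$ is the branch attached to that end. We thus obtain a triangulation of the universal cover whose vertices are the ends. Every end is a vertex, because it attracts an open set of trajectories. Any two triangles are joined by a finite chain of adjacent triangles.

Given a disc $U$ centered at $z_0$ and $\delta>0$, we call a function
\be\label{symbol}
\alpha(z,\e)=\alpha_0(z)+\int_0^\infty e^{-2ns}\hat\alpha(s,z)\,ds,\qquad n=e^{i\theta}/\e,
\ee
a {\it symbol} if $\alpha_0$ is bounded and holomorphic in $U$, and $\hat\alpha$ is holomorphic and bounded by a polynomial in $|s|$ for $|\Im s|<\delta$, $\Re s>-\delta$, $z\in U$. By the convolution theorem, symbols form a ring. A {\it monomial} is a function $\alpha e^{Z(z)/\e}$, where $\alpha$ is a symbol and $Z$ is holomorphic in $U$.

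\begin{lemma}\label{wkb}
Let $x_1$ be a point on a trajectory that joins the ends $a$ and $b$. If $U$ and $\delta$ are small enough, then the components of $s_a(x_1)$ and $s_b(x_1)$, as well as $W_{ab}$, are monomials. Moreover, $0<|s_a(x_1)|\,|s_b(x_1)|\le C|W_{ab}|$ in $U$ for small $\e$.
\end{lemma}

\begin{proof}
A) Let $x(w,z)$ solve $dx/dw=e^{i\theta}/\lambda(x,z)$, $x(0,z)=x_1$. On a bounded range of $\Re w$ it exists and stays close to the given trajectory, provided that $z\in U$ and $|\Im w|<\delta$. Near the poles the equation reads
\[
\frac{d\log\tau}{dw}=\gamma'(1+O(\tau))\quad(m=1),\qquad
\frac{d\tau^{1-m}}{dw}=\gamma'(1+O(\tau))\quad(m\ge2),
\]
where $\gamma'\ne0$ is continuous in $z$, and $\Re\gamma'\neq0$ if $m=1$. So the nearby solutions are trapped by the same two ends, and $\tau$ decays exponentially or like $|w|^{-1/(m-1)}$. Thus $x(w,z)$ is holomorphic in the whole strip $|\Im w|<\delta$, and $d\tau/dw=O(|w|^{-1-c})$ with some $c>0$, uniformly in $z$.

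Normalize the eigenvectors along the strip so that $P^{-1}P_w$ is off-diagonal. Such a $P$ is still holomorphic and invertible at $\tau=0$. Then $\phi=P^{-1}\varphi$ satisfies
\[
\phi_w=\begin{pmatrix}n&b_1\\b_2&-n\end{pmatrix}\phi,\qquad
|b_j(w,z)|\le\beta(\Re w),\quad\beta(s)=C(1+|s|)^{-1-c}.
\]

B) Direct differentiation shows that
\[
\phi=e^{nw}\Big[e_1+\int_0^\infty e^{-2ns}\binom{F_1}{F_2}(w,w-s)\,ds\Big]
\]
is a solution if $F_1,F_2$ are bounded holomorphic functions satisfying
\begin{align*}
F_1(w,v)&=\int_0^\infty b_1(w-s)F_2(w-s,v-s)\,ds,\\
F_2(w,v)&=b_2(v)+\int_v^wb_2(w')F_1(w',v)\,dw'.
\end{align*}
We solve these equations in the convex domain $|\Im w|<\delta$, $|\Im v|<\delta$, $\Re v<\Re w+\delta$. Put $C_1=\|\beta\|_1+2\|\beta\|_\infty$ and $L=6C_1$, and decrease $\delta\le1$ so that $L\delta\|\beta\|_\infty\le1$. In the norm
\[
\sup|F(w,v)|\exp\Big(-L\int_{-\infty}^{\Re w}\beta\Big)
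\]
the first integral operator is bounded by $1/L$, and the second by $eC_1$. Their composition is a contraction. So $F_1$ and $F_2$ exist, are bounded, and are holomorphic in $w,v,z$.

C) The equations show that $F_j(w,v)\to0$ as $w\to-\infty$, uniformly for real $v\le w$. Hence $P\phi$ tends to zero along the trajectory. So does $s_a$. Their Wronskian is constant, so they are proportional. Comparison with \eqref{rec} shows that $s_a=c_a(z)e^{Z_a(z)/\e}P\phi$, with holomorphic $c_a\ne0$ and $Z_a$. Setting $w=0$, we find that $e^{-Z_a/\e}s_a(x_1)$ is a vector of symbols. It tends to $c_aP(x_1)e_1$ as $\e\to0$. In the same way, $e^{-Z_b/\e}s_b(x_1)$ is a vector of symbols that tends to $c_bP(x_1)e_2$. The lemma follows.
\end{proof}

We apply Lemma \ref{wkb} to all edges of the triangulation, and to the trajectories through $x_1=0$ and $x_1=y$. Up to deck transformations there are finitely many edges, so one choice of $U$ and $\delta$ serves them all. We call $U$, with these data, a {\it chart}. Let $\Rs_U$ be the countable ring generated by the $W_{ab}$ for all edges, by the components of $s_a(0),s_b(0)$ for the trajectory through $0$, and by the components of $s_a(y),s_b(y)$ for the trajectory through $y$. For each triangle $abc$ we have
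\be\label{pl}
W_{ab}\,s_c=W_{cb}\,s_a+W_{ac}\,s_b .
\ee
Passing from triangle to triangle, we see that for every end $c$ the components of $s_c(0)$ are quotients of elements of $\Rs_U$. So are the entries of the transfer matrix of \eqref{ZS} from $0$ to $y$.

There are no real turning points when $Y>Y_0$. We can therefore fix a countable family of charts, such that the charts with $y=0$ cover $\Omega$ and, for each $y\in\Q$, the charts with this $y$ cover $\Omega\cap\{Y>Y_0\}$. An element of $\Rs_U$ is called {\it homogeneous of degree $h$}, where $h$ is a harmonic function in $U$, if it is a finite sum of monomials with $\Re Z=h$. Each element of $\Rs_U$ is a finite sum of homogeneous elements of $\Rs_U$ with distinct degrees.

We shall repeatedly use the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho}. A sequence $v_j$ of subharmonic functions in a domain, locally uniformly bounded above, either tends to $-\infty$ locally uniformly, or has a subsequence that converges in $\loc$ to a subharmonic function $v$. Along this subsequence $\limsup v_j\le v$ at every point.

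\begin{lemma}\label{E}
There is a set $E\subset(0,1]$, with $|E\cap(0,\e)|\le e^{-1/\sqrt\e}$ for all $\e$, such that the following holds in every chart. If $f=\sum f_h$ is a nonempty finite sum of nonzero homogeneous elements of $\Rs_U$ with distinct degrees $h$, then
\be\label{trop}
\e\log|f|\to\max h\quad\mbox{in }\loc(U)\qquad\mbox{as }\e\to0,\ \e\notin E .
\ee
\end{lemma}

\begin{proof}
First let $f\ne0$ be homogeneous of degree $h$. Then $f=e^{Z/\e}\sum_j\alpha_je^{i\omega_j/\e}$, where $\Re Z=h$, the $\omega_j$ are distinct real constants, and the $\alpha_j$ are nonzero symbols. The kernel in \eqref{symbol} is analytic at $s=0$. So, by Watson's lemma, a nonzero symbol has a nonzero asymptotic series in $\e$. Let $l$ be the lowest power of $\e$ that occurs in the $\alpha_j$, and let $z_1\in U$ be a point where one of its coefficients is not zero. With $p=1/\e$,
\[
F(p):=p^l\sum_j\alpha_j(z_1,1/p)e^{i\omega_jp}=\sum_jc_je^{i\omega_jp}+O(1/p),\qquad|\Im p|\le10,\quad\Re p\to\infty,
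\]
where not all $c_j$ vanish. Thus $F$ is bounded and holomorphic in a half-strip. The exponentials are linearly independent on $[0,1]$, and a translation of $p$ does not change the $|c_j|$. Hence $\max_{[N,N+1]}|F|$ is bounded away from zero for large $N$.

By Cartan's minimum modulus theorem \cite[Lecture 11]{Le}, the part of $[N,N+1]$ where $|F|<\sigma$ has measure at most $C\sigma^c$, with $C,c>0$ independent of $N$ and $\sigma$. Take $\sigma=\exp(-N^{2/3})$. There are countably many pairs $(U,f)$. For the $i$th pair we discard these parts for all $N\ge N_i\ge1$, where $N_i$ is so large that the discarded subset of $[p,\infty)$ has measure at most $2^{-i}e^{-\sqrt p}$ for every $p>0$. Let $E$ consist of the reciprocals of all discarded values. It satisfies the stated bound.

Let $\e\to0$ outside $E$. The subharmonic functions $\e\log|f|-h$ are bounded above by $O(\e)$ and tend to zero at $z_1$. Any limit of them is therefore nonpositive and vanishes at $z_1$, so it is zero by the maximum principle. This proves \eqref{trop} for homogeneous $f$. In the general case, one degree is strictly larger than the others at almost every point. So \eqref{trop} holds in measure, and by compactness in $\loc$.
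\end{proof}

From now on $\e\to0$ outside $E$, and we identify functions of $z,\e$ that agree for all small $\e\notin E$. By Lemma \ref{E}, each $\Rs_U$ is an integral domain, and
\[
\nu(f)=\lim\e\log|f|
\]
exists in $\loc(U)$ for every nonzero $f$ in its field of fractions. We put $\nu(0)=-\infty$.

The slopes $s_{a,2}(0)/s_{a,1}(0)$ do not depend on the chart. Each is meromorphic in $\Omega$ or identically infinite. The {\it field of scattering data} $K$ is the field generated over $\Q$ by the finite slopes. It is countable, and it embeds in the field of fractions of each $\Rs_U$. Thus $\nu(f)\in\loc(\Omega)$ is defined for every nonzero $f\in K$.

Fix a chart. We call an element of $K$ homogeneous if it is a quotient of two homogeneous elements of $\Rs_U$; its degree is the difference of their degrees. The homogeneous elements of degree zero, together with $0$, form a subfield $k\subset K$. The degrees of the nonzero homogeneous elements form a countable additive group $\Lambda$ of harmonic functions. For each $h\in\Lambda$ choose a nonzero $X_h\in K$ of degree $h$, with $X_0=1$. Then, by Lemma \ref{E},
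\be\label{graded}
X_hX_{h'}\in kX_{h+h'},\qquad\nu\Big(\sum c_hX_h\Big)=\max\{h:c_h\ne0\}\quad\mbox{for }c_h\in k .
\ee
So $\Os_U=\bigoplus_{h\in\Lambda}kX_h$ is a subring of $K$.

\begin{theorem}\label{structure}
a) For every chart, $K$ is the field of fractions of $\Os_U$.

b) For $y\in\Q$ and $v\in K^2\setminus\{0\}$, the limit $u^y_v=\lim\e\log|T(y,0)v|$ exists in $\loc(\Omega\cap\{Y>Y_0\})$, and $D[u^y]=0$ almost everywhere in this set.
\end{theorem}

\begin{proof}
Divide each vector $s_a(0)$ by one of its nonzero components $p_a$, and denote the result by $v_a\in K^2$. Let $K'\subset K$ be the field of fractions of $\Os_U$. It contains all homogeneous elements of $K$. To prove a), we must show that all the $v_a$ have components in $K'$.

Let $ab$ be the edge in the region that contains $x=0$, and let $abc$ be an adjacent triangle. By Lemma \ref{wkb}, the components of $v_a$ and $v_b$ are homogeneous. By \eqref{pl}, $v_c$ is proportional to
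\[
v_a+\frac{W_{ac}\,p_b}{W_{cb}\,p_a}\,v_b .
\]
The coefficient belongs to $K$, because $v_a,v_b,v_c\in K^2$, and it is a quotient of monomials. So the claim holds for the vertices of this triangle. For any two adjacent triangles $abc$ and $abd$, the quotient of monomials $W_{ac}W_{bd}/(W_{bc}W_{ad})$ is the cross-ratio of four slopes, and hence belongs to $K'$. The slope at $d$ is a rational function of this cross-ratio and of the three distinct slopes at $a,b,c$. Thus the claim passes to adjacent triangles, and a) follows.

The limit in b) exists because the transfer matrix of \eqref{ZS} from $0$ to $y$ has entries in the field of fractions of $\Rs_U$, for each chart attached to $y$. Since $\det T=1$, we have $D[u^y]\ge0$. If $a,b$ are the ends of the trajectory through $y$, the inequality of Lemma \ref{wkb} gives $u^y_{v_a}+u^y_{v_b}\le\nu(\det(v_a,v_b))$ in $U$.
\end{proof}

\section{Subharmonicity of the determinant}\label{det}

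We consider families $u=(u_v)$ of functions $u_v\in\loc(\Omega)$, indexed by $v\in K^2\setminus\{0\}$, and we put $u_0=-\infty$. Relations between such functions hold almost everywhere, and such a function is called subharmonic if it has a subharmonic representative. The relevant properties are:
\begin{itemize}
\item[(P1)] $u_{fv}=\nu(f)+u_v$ and $u_{v+v'}\le\max(u_v,u_{v'})$ for $f\in K$ and $v,v'\in K^2$;
\item[(P2)] $u_v$ is subharmonic in $U$ for every chart $U$ and every nonzero $v\in\Os_U^2$;
\item[(P3)] $u_v+u_{v'}\ge\nu(\det(v,v'))$ for all $v,v'$, that is, $D[u]\ge0$.
\end{itemize}

\begin{theorem}\label{subD}
If $u$ satisfies {\rm(P1)--(P3)}, then $D[u]$ is subharmonic in $\Omega$.
\end{theorem}

To prove Theorem \ref{subD}, we first need its finite-dimensional version. Let $V$ be a finite-dimensional vector space over a countable field $k$. A {\it weight} on $V$ is a function $N:V\setminus\{0\}\to\R$, with $N(0)=-\infty$, such that $N(cv)=N(v)$ for $c\in k\setminus\{0\}$ and $N(v+v')\le\max(N(v),N(v'))$. Its sublevel sets form a flag of subspaces. A basis is {\it adapted} to $N$ if each of these subspaces is spanned by a part of the basis. Equivalently, the weight of any linear combination is the largest weight of the basis vectors that occur in it. Put
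\[
\vol(N,V)=\min_\Bs\sum_{v\in\Bs}N(v),
\]
where $\Bs$ runs over all bases. Every adapted basis attains the minimum, because it has the largest possible number of vectors in each sublevel set.

Any two flags have a common adapted basis. Applying this to the flag of $N$ and a subspace $W$, we get $\vol(N,V)=\vol(N,W)+\vol(N,V/W)$, where $V/W$ carries the weight $\min_{w\in W}N(v+w)$. Consequently, if two weights satisfy $|N-N_0|\le C$, then
\be\label{codim}
\big|\vol(N,V)-\vol(N_0,V)-\vol(N,W)+\vol(N_0,W)\big|\le C\dim(V/W).
\ee

\begin{lemma}\label{finite}
Let $u_v\not\equiv-\infty$, $v\in V\setminus\{0\}$, be subharmonic functions in a disc $U$, such that $u_{cv}=u_v$ for $c\in k\setminus\{0\}$ and $u_{v+v'}\le\max(u_v,u_{v'})$. Then $F=\inf_\Bs\sum_{v\in\Bs}u_v$ is subharmonic.
\end{lemma}

\begin{proof}
A) We first regularize. The function $F$ is finite almost everywhere, so it is enough to obtain it locally as a decreasing limit of subharmonic functions. All the $u_v$ are dominated by the maximum over one basis. After shrinking $U$, they have a common upper bound. Replacing $u_v$ by $\max(u_v,-L)$ preserves the hypotheses, and the corresponding infimum decreases to $F$ as $L\to\infty$. So we may assume that $|u_v|\le L$ for all $v$. For $\delta>0$ put
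\[
u^\delta_v(z)=\sup_{z'\in U}\big(u_v(z')-|z-z'|^2/\delta\big).
\]
For each $z$, the map $v\mapsto u_v^\delta(z)$ is a weight. The function $u_v^\delta+|z|^2/\delta$ is convex, being a supremum of affine functions. Only the points with $|z'-z|\le\sqrt{2L\delta}$ matter. So, at a greater distance from $\partial U$, the continuous function $u^\delta_v$ is a supremum of translates of $u_v$ minus constants, and is therefore subharmonic. By upper semicontinuity, $u_v^\delta\downarrow u_v$ as $\delta\downarrow0$, and the corresponding infima decrease to $F$. Thus we may assume that all the functions $u_v+|z|^2/\delta$ are convex.

B) We claim that $F+(\dim V)|z|^2/\delta$ is convex. Put $F_\Bs=\sum_{v\in\Bs}u_v$. Given two points, choose a basis $\Bs$ adapted to the weights at both of them. Then $F_\Bs\ge F$, with equality at the two points, and $F_\Bs+(\dim V)|z|^2/\delta$ is convex. This gives the convexity inequality on the segment between the points.

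C) By B), the Laplacian of $F$ is a measure with a nonnegative singular part. By Alexandrov's theorem, $F$ and all the $F_\Bs$ have second order Taylor expansions almost everywhere, and the density of the absolutely continuous part of the Laplacian is the trace of the Hessian \cite[Sect. 6.3, 6.4]{EG}. The countably many sets $\{F=F_\Bs\}$ cover the disc. Almost every point of such a set is a point of density at which both expansions exist, and there the two Hessians coincide. The trace of the Hessian of $F_\Bs$ is nonnegative, since $F_\Bs$ is subharmonic. Hence $\Delta F\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subD}]
Fix a chart $U$. Since $\Lambda$ is a countable abelian group, there are finite sets $\Sigma_j\subset\Lambda$ such that $|(\Sigma_j+h)\setminus\Sigma_j|=o(|\Sigma_j|)$ for every $h\in\Lambda$. (Take large boxes in an increasing sequence of finitely generated subgroups.) Let $V_j\subset\Os_U^2$ be the $k$-space with the basis $X_he_1,X_he_2$, $h\in\Sigma_j$, and put
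\[
D_j=\frac1{|\Sigma_j|}\Big(\vol(u,V_j)-2\sum_{h\in\Sigma_j}h\Big).
\]
Inequalities between subharmonic functions that hold almost everywhere hold everywhere. So Lemma \ref{finite} applies, and $D_j$ is subharmonic. The given basis shows that $D_j\le u_{e_1}+u_{e_2}$. By the compactness theorem, it suffices to prove that $D_j\to D[u]$ almost everywhere.

Fix a point $z$ at which all our countably many functions are finite and all the relations (P1), (P3), \eqref{graded} hold. In the rest of the proof everything is evaluated at $z$. Put $N(v)=u_v$ and $N_0(v)=\max(\nu(v_1),\nu(v_2))$. By \eqref{graded}, the given basis of $V_j$ is adapted to $N_0$, so that
\[
|\Sigma_j|\,D_j=\vol(N,V_j)-\vol(N_0,V_j).
\]
By symmetry, assume that $N(e_1)\ge N(e_2)$. Property (P1) gives $N\le N_0+N(e_1)$. Property (P3) with $v'=e_1,e_2$ gives $N\ge N_0-N(e_1)$. Thus $N-N_0$ is bounded.

We next diagonalize $N$ and $N_0$ together, up to an error $\delta>0$. The infimum of $N(e_2+fe_1)$ over $f\in K$ is finite. Choose $b=e_2+fe_1$ so that $N(b)$ is within $\delta$ of it and $N(b)\le N(e_2)$. Then $N(fe_1)\le N(e_2)\le N(e_1)$, so $\nu(f)\le0$. For $v=f_1e_1+f_2b$ it follows that
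\[
N_0(v)=\max(\nu(f_1),\nu(f_2)).
\]
The choice of $b$ gives $N(f_2b)\le N(v)+\delta$, and then (P1) gives $N(f_1e_1)\le N(v)+\delta$. Therefore
\[
N_1-\delta\le N\le N_1,\qquad\mbox{where}\quad N_1(v)=\max\big(\nu(f_1)+N(e_1),\,\nu(f_2)+N(b)\big).
\]
Since $\det(e_1,b)=1$, expanding $\det(v,v')$ in the basis $e_1,b$ shows that $D[N_1]=N(e_1)+N(b)$. So this number differs from $D[u]$ by at most $2\delta$.

By Theorem \ref{structure} a), there is a nonzero $p\in\Os_U$ with $pb\in\Os_U^2$. The components of $pb$ involve finitely many degrees. Hence the set $\Sigma_j'$ of those $h\in\Sigma_j$ for which $X_hpb\in V_j$ has $(1-o(1))|\Sigma_j|$ elements. The vectors $X_he_1$ and $X_hpb$, $h\in\Sigma_j'$, span a subspace $W_j\subset V_j$ of codimension $o(|\Sigma_j|)$. By \eqref{graded}, they form a basis of $W_j$ adapted to both $N_0$ and $N_1$. Thus
\[
\vol(N_1,W_j)-\vol(N_0,W_j)=|\Sigma_j'|\,\big(N(e_1)+N(b)\big).
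\]
Replacing $N_1$ by $N$ changes the left hand side by at most $2\delta|\Sigma_j|$. Now \eqref{codim} gives $\limsup|D_j-D[u]|\le4\delta$. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{Global continuation principle}\label{global}

We can now state the scalar problem announced in Section \ref{intro}. Given $(x,t)\in\R^2$, it asks for a family $u$ that satisfies (P1)--(P3) and the boundary condition
\begin{itemize}
\item[(P4)] there is a constant $C$ such that, for all $v\in K^2$ and $y\in\Q$,
\begin{align*}
u_v&\le\max(\nu(v_1),\nu(v_2))+CY(1+|z|)&&\mbox{in }\Omega,\\
u_v&\le u_v^y+C+Y|x+2t\xi-y|&&\mbox{in }\Omega\cap\{Y>Y_0\}.
\end{align*}
\end{itemize}
All the data of this problem were constructed in Section \ref{field} from the initial condition. The external parameters $x,t$ enter only through the last line.

\begin{theorem}\label{unique}
If $u$ satisfies {\rm(P1)--(P4)}, then $D[u]=0$, and $u'\le u$ for every family $u'$ that satisfies {\rm(P1)}, {\rm(P2)} and {\rm(P4)}. In particular, problem {\rm(P1)--(P4)} has at most one solution.
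\end{theorem}

\begin{proof}
The family $w_v=\max(u_v,u'_v)$ satisfies (P1)--(P4). By Theorem \ref{subD}, $D[w]$ is subharmonic in $\Omega$. The basis $e_1,e_2$ and the first line of (P4) give
\[
0\le D[w]\le2CY(1+|z|).
\]
So $D[w]$ extends subharmonically across the finitely many points removed from the half-plane, and it has zero boundary values on $\R$. For $Y>Y_0$, the second line of (P4) and Theorem \ref{structure} b) give $D[w]\le2C+2Y|x+2t\xi-y|$ for all $y\in\Q$. Hence $D[w]\le2C$ there. By the Phragm\'en--Lindel\"of theorem in the strip $0<Y<Y_0+1$, the function $D[w]$ is bounded in the whole half-plane. By the same theorem in the half-plane, $D[w]=0$. Since $u\le w$, also $D[u]=0$.

Fix a point $z$ outside a null set, and let $\delta>0$. Choose a basis $a,b$ of $K^2$ with $w_a+w_b\le\nu(\det(a,b))+\delta$ at $z$. For $v=f_1a+f_2b$, property (P3) of $u$ gives
\[
u_v\ge\nu(\det(v,b))-u_b\ge\nu(f_1)+\nu(\det(a,b))-w_b\ge w_{f_1a}-\delta .
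\]
In the same way, $u_v\ge w_{f_2b}-\delta$. By (P1), $u_v\ge w_v-\delta$. Thus $u=w\ge u'$.
\end{proof}

\begin{theorem}\label{exist}
For every $(x,t)\in\R^2$, problem {\rm(P1)--(P4)} has a unique solution $u^{x,t}$. If $\e_j\to0$ outside $E$, $(x_j,t_j)\to(x,t)$ and $(x'_j,t'_j)\to(x',t')$, then, in $\loc(\Omega)$,
\begin{align}
\e_j\log|T(x_j,t_j)v|&\to u_v^{x,t}\qquad\mbox{for all }v\in K^2\setminus\{0\},\label{lim1}\\
\e_j\log\|T(x'_j,t'_j)T(x_j,t_j)^{-1}\|&\to\sup_{v\ne0}\big(u_v^{x',t'}-u_v^{x,t}\big).\label{lim2}
\end{align}
\end{theorem}

\begin{proof}
Write $T=T(x_j,t_j)$ and $T'=T(x_j',t_j')$. Given $v\ne0$ and a chart $U$, choose a nonzero $p\in\Rs_U$ with $pv\in\Rs_U^2$. The functions $\e_j\log|Tpv|$ are subharmonic in $U$. By \eqref{b1}, they differ by a bounded amount from $\e_j\log|pv|$, which converges by Lemma \ref{E}. So they form a precompact sequence in $\loc(U)$. Since $\e_j\log|p|$ converges, the same is true of $\e_j\log|Tv|$.

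By a diagonal argument, every subsequence has a further subsequence along which $\e_j\log|Tv|$ converges in $\loc(\Omega)$ for all $v$. Let $u$ be the family of limits. Property (P1) is immediate, (P3) follows from $|Tv|\,|Tv'|\ge|\det(v,v')|$, and (P4) follows from Theorem \ref{bounds}. If $v\in\Os_U^2$, then $p$ can be chosen homogeneous. Then $\nu(p)$ is harmonic and $u_v+\nu(p)$ is subharmonic, which is (P2). So a solution exists. By Theorem \ref{unique}, it does not depend on the subsequence, and \eqref{lim1} follows.

The left hand sides of \eqref{lim2} are subharmonic and locally uniformly bounded. Let $G$ be a subsequential limit, and write $u=u^{x,t}$, $u'=u^{x',t'}$. Clearly $G\ge u'_v-u_v$ for all $v\ne0$. For any basis $a,b$ of $K^2$, Cramer's rule gives
\[
\|T'T^{-1}\|\le\frac{|T'a|\,|Tb|+|Ta|\,|T'b|}{|\det(a,b)|}.
\]
Hence $G\le\sup_v(u_v'-u_v)+u_a+u_b-\nu(\det(a,b))$. Taking the infimum over all bases and using $D[u]=0$, we obtain \eqref{lim2}.
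\end{proof}

We now combine Theorems \ref{trace} and \ref{exist} to prove the global continuation principle.

\begin{theorem}\label{main}
Let $q(x,t,\e)$ be the solution of \eqref{NLS} with rational data, and let $E$ be the set from Lemma \ref{E}. There is a weakly continuous family $\rho_t$, $t\in\R$, of positive measures of mass $M$ on $\X$, such that
\[
\lim_{\e\to0,\ \e\notin E}\int_\X\chi(x)\,|q(x,t,\e)|^2dx=\int_\X\chi\,d\rho_t
\]
for every bounded continuous function $\chi$, locally uniformly in $t\in\R$. For every $t$ and almost all pairs $x<x'$ (with $x'<x+2\pi$ on the circle),
\be\label{formula}
\rho_t([x,x'])=\lim_{R\to\infty}\Big\langle Y(x'-x)-\sup_{v\ne0}\big(u_v^{x',t}-u_v^{x,t}\big)\Big\rangle_R ,
\ee
where $R$ runs through the integers. The momentum density $\e\,\Im(\bar qq_x)$ converges in the sense of distributions on $\X\times\R$ in the same limit.
\end{theorem}

\begin{proof}
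Let $\e_j\to0$ outside $E$, and let $t_j\to t$. By the tightness in Theorem \ref{trace}, or by the compactness of the circle, every subsequence of $|q(x,t_j,\e_j)|^2dx$ has a further subsequence that converges weakly to a measure $\rho$ of mass $M$. The masses of the intervals $[x,x']$ then converge for almost all pairs $x,x'$.

Denote the average in \eqref{formula} by $L_R(x,x')$. Let $\Pi$ be a compact set of admissible pairs, and let $R$ be so large that Theorem \ref{trace} applies on $\Pi$. By \eqref{lim2} and the bound $0\le\ell\le CY|z|^{-2}$, we have $\langle\ell\rangle_R\to L_R$ at every point of $\Pi$. We integrate \eqref{tr} over $\Pi$ and pass to the limit by bounded convergence. This gives
\[
\iint_\Pi\big|\rho([x,x'])-L_R(x,x')\big|\,dx\,dx'\le C_\Pi R^{-2}.
\]
The right hand side is summable over the integers $R$, so \eqref{formula} holds for $\rho$ almost everywhere. Hence $\rho=\rho_t$ depends only on $t$, and the whole sequence converges. Since $t_j\to t$ was arbitrary, $\rho_t$ is weakly continuous and the convergence is locally uniform in $t$.

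Finally, the momentum density $m=\e\,\Im(\bar qq_x)$ satisfies $\partial_t|q|^2+\partial_xm=0$. On the line this gives $m=-\partial_t\int_{-\infty}^x|q|^2$, which converges. On the circle it shows that $\partial_xm$ converges, while $\int_\X m\,dx=\int_\X A^2S'dx$ depends neither on $t$ nor on $\e$. So $m$ converges in this case as well.
\end{proof}

\end{document}
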